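\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\Kh}{\widehat K}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sec}{Sec}
\DeclareMathOperator{\Ram}{Ram}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\spe}{sp}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[The section conjecture in equal characteristic]
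{The section conjecture fails over local fields of positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be a local field of characteristic $p>0$, and let $X/K$
be a smooth proper geometrically connected curve of genus at
least two. We prove that the section conjecture for the full
\'etale fundamental group of $X$ is false over every sufficiently
large finite extension of $K$, and over $K$ itself if $X$ has good
reduction. No isotriviality is assumed, and the failure persists
when points over the completed perfect closure of $K$ are allowed.
We construct continuum many section classes which lift to the
absolute Galois group of the function field and have neighborhoods
of index divisible by arbitrarily large powers of $p$.
The weak and birational forms of the conjecture therefore fail as
well. In the case of good reduction, we determine exactly which
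subgroups of the fundamental group of the special fiber occur as
ramification groups of sections.
The proof splits the decomposition group of a component of the
special fiber so that a Sylow $p$-subgroup is normalized, and
twists the splitting by wildly ramified cocycles.
Raynaud's theorem on $p$-ranks of \'etale covers shows that the
twists remain visible in the fundamental group of $X$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\label{sec:introduction}

We disprove the analogue of the $p$-adic section conjecture over
local fields of positive characteristic. Every proper hyperbolic
curve over such a field becomes a counterexample after a finite
extension, and the sections that we construct are not even limits
of sections coming from points.

Grothendieck conjectured that the rational points of a proper
hyperbolic curve over a number field correspond bijectively to the
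conjugacy classes of splittings of its fundamental-group extension.
The same assertion can be made over a local field. A proof over
finite extensions of $\Q_p$ has recently been announced by
OpenAI~\cite{OpenAI}. The remaining nonarchimedean local fields
are the fields $\mathbb F_q((t))$. Over these fields the statement
needs two adjustments. Constant curves must be excluded, since they
inherit the nongeometric sections that exist over a finite field.
Points must also be taken in the completion of the perfect closure,
since that field has the same absolute Galois group.
The question is whether these adjustments suffice.

Let $K$ be a local field of characteristic $p>0$ with residue field
$k$, and let $\Kh$ be the completion of its perfect closure.
Let $X/K$ be a smooth proper geometrically connected curve of genus
at least two, and consider
\begin{equation}\label{eq:extension}
 1\longrightarrow\Delta\longrightarrow\pi_1(X)
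 \longrightarrow G_K\longrightarrow1,
\end{equation}
where $\pi_1$ is the \'etale fundamental group.
Write $\Sec(X)$ for the set of $\Delta$-conjugacy classes of
continuous sections. A section is \emph{geometric} if it comes from
a point of $X(\Kh)$, and \emph{birationally liftable} if it comes
from a section of $G_{K(X)}\to G_K$.
It has \emph{unbounded index} if, for every $r$, it lifts to a
connected finite \'etale cover of $X$ all of whose closed points
over $\Kh$ have degree divisible by $p^r$.
Such a section is not geometric.

If $X$ has good reduction with special fiber $X_k$, there is a
specialization homomorphism $\spe:\pi_1(X)\to\pi_1(X_k)$.
The \emph{ramification group} of a section $s$ is then
\[
 \Ram(s)=\spe\bigl(s(I_K)\bigr)\subseteq\pi_1(X_{\bar k}),
\]
where $I_K\subset G_K$ is the inertia group. It is trivial when $s$
is geometric.

\begin{theorem*}[Main theorem]
Let $K$ and $X$ be as above.
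\begin{enumerate}[label=\textup{(\roman*)}]
\item
Suppose that $X$ has stable reduction over $K$ and that some
component of the special fiber is geometrically irreducible.
Then $\Sec(X)$ contains $2^{\aleph_0}$ birationally liftable
classes of unbounded index.
\item
For arbitrary $X$, there is a finite separable extension $K_0/K$
such that the conclusion of \textup{(i)} holds over every finite
extension of $K_0$.
\item
Suppose that $X$ has good reduction. A closed subgroup of
$\pi_1(X_{\bar k})$ is the ramification group of a section if and
only if it is pro-$p$ and its normalizer in $\pi_1(X_k)$ maps onto
$G_k$.
\end{enumerate}
In particular, for every $r\geq1$ there is a non-isotrivial smooth
proper geometrically connected curve $Y/K$ of genus at least two
such that $G_{K(Y)}\to G_K$ splits, although every closed point of
$Y_{\Kh}$ has degree divisible by $p^r$.
\end{theorem*}

These assertions are proved in Corollary~\ref{cor:stable},
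Theorem~\ref{thm:good}, and Corollary~\ref{cor:weak}.
In the case of good reduction, sections of unbounded index can be
chosen to agree with the section of any given point on the whole
geometrically prime-to-$p$ quotient
(Corollary~\ref{cor:prime-to-p}).
The birational form of the conjecture fails for every smooth proper
curve with a rational point, whatever its genus or reduction
(Corollary~\ref{cor:birational}).

Over $p$-adic fields, Koenigsmann proved the birational section
conjecture \cite{Koenigsmann}, and Stix proved that a curve of
positive genus with a section has index a power of $p$
\cite{StixIndex}. Pop and Stix showed that every section lies in
the decomposition group of a valuation of the function field
\cite{PopStix}. They observed that the $p$-adic conjecture is
thereby reduced to showing that such a decomposition group splits
only when the valuation comes from a rational point.
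This is the step that fails in equal characteristic: our sections
lie in decomposition groups of divisorial valuations.

Nongeometric sections over $p$-adic fields are known for several
proper quotients of \eqref{eq:extension}. Hoshi found them for
geometrically pro-$p$ quotients \cite{Hoshi}. Sa\"{\i}di found them
for geometrically prime-to-$p$, metabelian, and other quotients;
see \cite{SaidiExistence,SaidiFurther}.
These are the closest earlier results known to us.
Our examples concern the full fundamental group.
The notion of ramification of a section, and the weight argument
which excludes tame ramification, are due to Stix
\cite[Ch.~8]{StixBook}. That argument gives the necessity in
part~(iii). Our contribution there is the converse.

The construction rests on the inequality
$\operatorname{cd}_pG_K\leq1$, which has no counterpart for
$p$-adic fields. Its use to split extensions by wild inertia goes
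back to Kuhlmann, Pank, and Roquette \cite{KPR}, and the abundance
of solutions to embedding problems with $p$-group kernel in
characteristic $p$ is familiar from work of Harbater
\cite{Harbater}. Let $Z$ be a geometrically irreducible component
of multiplicity one in the special fiber. Its decomposition group
is an extension of $G_{k(Z)}\times_{G_k}G_K$ by a pro-$p$ group.
Every lift of Frobenius to $G_{k(Z)}$ therefore gives rise to a
birational section. A Frattini argument selects a lift for which
this section normalizes a Sylow $p$-subgroup of the geometric
decomposition group. We then twist by cocycles with values in that
subgroup.

To distinguish the twists from geometric sections, we pass to the
stable model of an \'etale cover on which $Z$ acquires genus at
least two. Raynaud's theorem \cite{Raynaud} implies that the Sylow
subgroup has infinite image in the associated quotient of
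$\pi_1(X)$. A suitable twist sends inertia to a group containing
this image. For the section of a point, the image of inertia has
bounded order. Comparing the two gives the divisibility of the
index.

The argument is local. It does not decide the section conjecture
for non-isotrivial curves over global function fields.

Section~\ref{sec:conventions} fixes the conventions.
Section~\ref{sec:cocycles} constructs the cocycles, and
Section~\ref{sec:decomposition} constructs the section to be
twisted. Section~\ref{sec:index} relates ramification to the index.
The main results are deduced in Section~\ref{sec:proofs}.

\section{Sections, neighborhoods, and valuations}
\label{sec:conventions}

All homomorphisms and cocycles of profinite groups are continuous.
Orders of profinite groups are supernatural numbers.

\subsection{Sections attached to points}

Let $\cO_K$ be the valuation ring of $K$, let $t$ be a uniformizer,
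and put $q=\#k$. Fix a separable closure $K^s$, with residue field
$\bar k$. We have an exact sequence
\[
 1\longrightarrow I_K\longrightarrow G_K\longrightarrow G_k
 \longrightarrow1,
\]
and $G_k\cong\widehat\Z$ is generated by Frobenius.

The field $\Kh$ is perfect and has residue field $k$.
By Krasner's lemma, $G_{\Kh}=G_K$, compatibly with inertia.
Since $X$ is proper, base change also identifies $\pi_1(X_{\Kh})$
with $\pi_1(X)$ \cite[Exp.~X, Cor.~1.8]{SGA1}.
Thus, for a finite extension $M/\Kh$, a point $x\in X(M)$ gives a
homomorphism
\[
 s_x:G_M\longrightarrow\pi_1(X)
\]
over $G_K$, well defined up to $\Delta$-conjugacy.
The geometric sections are those obtained with $M=\Kh$.

The group $\Delta$ is topologically finitely generated, and $K$ has
only countably many finite extensions in $K^s$. Hence $\pi_1(X)$ is
countably based, and $\#\Sec(X)\leq2^{\aleph_0}$.

\subsection{Neighborhoods and the index}

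A \emph{neighborhood} of a section $s$ is the cover $X_U\to X$
attached to an open subgroup $U\subseteq\pi_1(X)$ containing
$s(G_K)$. The curve $X_U$ is geometrically connected over $K$, and
$s$ is a section for $X_U$. If $s$ is birationally liftable for $X$,
then it is birationally liftable for $X_U$, because $G_{K(X_U)}$ is
the inverse image of $U$ in $G_{K(X)}$.

Let $\ind(X_U)$ be the greatest common divisor of the degrees of the
closed points of $(X_U)_{\Kh}$. It divides the usual index of $X_U$
over $K$. By definition, $s$ has unbounded index when every power
of $p$ divides $\ind(X_U)$ for some neighborhood $X_U$.
Every neighborhood of a geometric section has a $\Kh$-point.
The same is true for a limit of geometric sections, in the topology
on $\Sec(X)$ defined by neighborhoods. A section of unbounded index
is therefore not such a limit.

\subsection{Smooth and essential valuations}

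Put $F=K(X)$. We call a discrete valuation $w$ of $F$ \emph{smooth}
if it is attached to a geometrically irreducible component of
multiplicity one in the special fiber of a normal proper model of
$X$ over $\cO_K$. Equivalently, $w$ extends the valuation of $K$,
the element $t$ is a uniformizer for $w$, and the residue field
$\kappa$ is a function field in one variable with exact constant
field $k$.

We call $w$ \emph{essential} if there are a connected finite \'etale
cover $Y\to X$ and an extension of $w$ to $K(Y)$ whose residue field
has genus at least two. The cover $Y$ need not be geometrically
connected over $K$.

\begin{lemma}\label{lem:essential}
Suppose that $X$ has a stable model over $\cO_K$, and let $Z$ be a
geometrically irreducible component of its special fiber.
The valuation attached to $Z$ is smooth and essential.
\end{lemma}

\begin{proof}
A stable model is normal with reduced special fiber, so the
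valuation is smooth. Fix a prime $\ell\geq5$ different from $p$.
We use the standard description of prime-to-$p$ covers of a curve
with stable reduction \cite{AMO,SaidiGraph}.
The maximal pro-$\ell$ quotient of $\Delta$ is the pro-$\ell$
completion of the fundamental group of a closed oriented surface.
This surface is cut by disjoint homotopically nontrivial simple
closed curves, one for each geometric node, into subsurfaces
corresponding to the geometric components. A Galois cover with
$\ell$-group induces tame Galois covers of the normalized components.
These are branched only at the branches of the nodes, and the
ramification index at a node is the order of the corresponding
simple closed curve in the Galois group.

Orientable surface groups are residually finite $\ell$-groups
\cite{Baumslag}. Choose a finite $\ell$-group quotient in which none
of these curves is trivial. Let $h$ be the genus of the normalization
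of $Z_{\bar k}$, and let $n$ be the number of its points above nodes.
For an induced connected cover of this normalization, of degree $d$
and genus $h'$, the Riemann--Hurwitz formula gives
\[
 2h'-2\geq d\left(2h-2+\tfrac45\,n\right).
\]
By stability, either $h\geq2$, or $h=1$ and $n\geq1$, or $h=0$ and
$n\geq3$. The right side is positive in each case, so $h'\geq2$.
The cover is defined over a finite separable extension of $K$ and
is then a finite \'etale cover of $X$.
\end{proof}

\section{Cocycles with pro-\texorpdfstring{$p$}{p} coefficients}
\label{sec:cocycles}

This section concerns only the group $G_K$. We show that it has many
cocycles with values in a given pro-$p$ group, and that they can be
made surjective on inertia.

\subsection{Lifting and finite coefficients}

\begin{lemma}\label{lem:lifting}
Let $B\to B'$ be a surjection of profinite groups with pro-$p$
kernel. Every homomorphism $G_K\to B'$ lifts to $B$.
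If $Q\to Q'$ is an equivariant surjection of pro-$p$ groups with
continuous $G_K$-action, then $Z^1(G_K,Q)\to Z^1(G_K,Q')$ is
surjective.
\end{lemma}

\begin{proof}
The absolute Galois group of a field of characteristic $p$ has
$p$-cohomological dimension at most one
\cite[Ch.~II, \S2.2, Prop.~3]{Serre}. This is equivalent to the first
assertion \cite[Ch.~I, \S3.4, Prop.~16]{Serre}.
For the second, apply the first to
$Q\rtimes G_K\to Q'\rtimes G_K$.
\end{proof}

\begin{lemma}\label{lem:infinite}
Let $A$ be a nonzero finite $\Fp[G_K]$-module.
Then $H^1(G_K,A)$ is infinite.
\end{lemma}

\begin{proof}
Give $V=A\otimes_{\Fp}K^s$ the diagonal action, and let $\Phi$ act on
$V$ by the $p$th power map on the second factor. The Artin--Schreier
sequence
\[
 0\longrightarrow A\longrightarrow V
 \xrightarrow{\Phi-1}V\longrightarrow0
\]
gives an injection $E/(\Phi-1)E\hookrightarrow H^1(G_K,A)$, where
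$E=V^{G_K}$. By Galois descent, $E$ is a $K$-vector space of
dimension $\dim A>0$.

Choose an $\Fp$-basis of $A$ and use the associated maximum norm on
$V$. It satisfies $|\Phi x|=|x|^p$. For $R\geq1$, let
$B_R=\{x\in E:|x|\leq R\}$, a compact open subgroup of $E$.
We have $(\Phi-1)B_1\subseteq B_1$, and $|(\Phi-1)x|=|x|^p$ when
$|x|>1$. Hence
\[
 (\Phi-1)E\cap B_{R^p}=(\Phi-1)B_R.
\]
The image of this group in $B_{R^p}/B_1$ has at most $[B_R:B_1]$
elements. Consequently,
\[
 \#\bigl(E/(\Phi-1)E\bigr)\geq[B_{R^p}:B_R],
\]
and the right side tends to infinity with $R$.
\end{proof}

\subsection{Wild twists of a homomorphism}

Let $\Lambda$ be a profinite group, let $\phi_0:G_K\to\Lambda$ be a
homomorphism, and let $P\subseteq\Lambda$ be a closed subgroup
normalized by $\phi_0(G_K)$. Then $G_K$ acts on $P$ by conjugation
through $\phi_0$. For $c\in Z^1(G_K,P)$, the map
\[
 c\phi_0:\gamma\longmapsto c(\gamma)\phi_0(\gamma)
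\]
is a homomorphism, which we call a \emph{$P$-twist} of $\phi_0$.

\begin{proposition}[Wild twists]\label{prop:twists}
Suppose that $\Lambda$ is countably based, that $P$ is pro-$p$, and
that $\phi_0(I_K)$ is finite. Put $I_0=I_K\cap\ker\phi_0$.
There is a $P$-twist $\phi$ with
\[
 \phi(I_0)=P.
\]
If $P$ is infinite, there are $2^{\aleph_0}$ such twists, no two of
which are conjugate in $\Lambda$.
\end{proposition}

\begin{proof}
The subgroup $I_0$ is open in $I_K$ and normal in $G_K$.
It acts trivially on $P$, so every cocycle restricts to a
homomorphism on $I_0$.

Choose a decreasing sequence $W_j$ of open normal subgroups of
$\Lambda$ with trivial intersection and $W_0=\Lambda$.
Refine the chain $P\cap W_j$, after omitting repetitions, to a chain
\[
 P=P_0\supset P_1\supset P_2\supset\cdots
\]
of open $G_K$-stable normal subgroups such that no further such
subgroup lies between consecutive terms. The chain terminates
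exactly when $P$ is finite.
A nontrivial normal subgroup of a finite $p$-group meets its center.
Thus $A_n=P_n/P_{n+1}$ is central in $P/P_{n+1}$ and is a simple
$\Fp[G_K]$-module.

Call a cocycle $c_n:G_K\to P/P_n$ \emph{full} if $c_n(I_0)=P/P_n$.
We claim that a full cocycle $c_n$ has infinitely many full lifts to
$P/P_{n+1}$. By Lemma~\ref{lem:lifting}, it has a lift $c'$.
Since $A_n$ is central, its lifts are the products $ac'$ with
$a\in Z^1(G_K,A_n)$. There are infinitely many of these by
Lemma~\ref{lem:infinite}.

For any of the cocycles $c$ under consideration, we have
\begin{equation}\label{eq:equivariance}
 c(\gamma\tau\gamma^{-1})
 =c(\gamma)\cdot\gamma\bigl(c(\tau)\bigr)\cdot c(\gamma)^{-1}
 \qquad(\gamma\in G_K,\ \tau\in I_0).
\end{equation}
Put $I'=\ker(c_n|_{I_0})$. This group is open in $I_K$, and
\eqref{eq:equivariance} shows that it is normal in $G_K$.
The same identity shows that $ac'$ restricts to a $G_K$-equivariant
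homomorphism $I'\to A_n$. By simplicity, this restriction is either
zero or surjective. In the latter case $ac'$ is full.

The set of $a$ for which the restriction is zero is either empty or a
coset of $Z^1(G_K/I',A_n)$. The group $G_K/I'$ is an extension of
$\widehat\Z$ by a finite group, so it is topologically finitely
generated. Hence $Z^1(G_K/I',A_n)$ is finite, and the claim follows.

Starting from the trivial cocycle $c_0$ and passing to the limit, we
obtain $c\in Z^1(G_K,P)$ for which $c(I_0)$ is dense in $P$.
By compactness, $c(I_0)=P$. This proves the first assertion.

Now suppose that $P$ is infinite. After passing to a subsequence, we
may assume that the groups $P\cap W_j$ strictly decrease.
Distinct cocycles with values in $P/(P\cap W_j)$ define distinct
homomorphisms $G_K\to\Lambda/W_j$. By the claim, a full cocycle at
level $j$ has infinitely many full lifts at level $j+1$.
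Since $\Lambda/W_{j+1}$ is finite, two of these lifts define
nonconjugate homomorphisms to $\Lambda/W_{j+1}$.
Choosing two such lifts at every stage produces an infinite binary
tree. Its $2^{\aleph_0}$ branches give twists with $\phi(I_0)=P$.
Two different branches are nonconjugate in the finite quotient at
which they separate, and therefore in $\Lambda$.
\end{proof}

\section{Decomposition groups of smooth valuations}
\label{sec:decomposition}

Let $w$ be a smooth valuation of $F$ with residue field $\kappa$.
Choose a separable closure $F^s\supset K^s$ and an extension $\bar w$
of $w$ to $F^s$. Write
\[
 I_w\subset D\subset G_F
\]
for its inertia and decomposition groups, and put
$D^0=\ker(D\to G_K)$.

We will repeatedly use the Frattini argument: if $R$ is a closed
normal subgroup of a profinite group $B$, and $S$ is a Sylow subgroup
of $R$, then $B=R\cdot N_B(S)$.

\subsection{Comparison with a fiber product}

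\begin{lemma}\label{lem:fiber-product}
The natural homomorphism
\[
 D\longrightarrow G_\kappa\times_{G_k}G_K
\]
is surjective and has pro-$p$ kernel. Consequently, every
homomorphism $\rho:G_K\to G_\kappa$ over $G_k$ is induced by a
section of $D\to G_K$.
\end{lemma}

\begin{proof}
Both groups map onto $G_\kappa$, with kernels $I_w$ and $I_K$,
respectively. It suffices to prove that $I_w\to I_K$ is surjective
with pro-$p$ kernel.

The fixed field of $I_w$ is unramified over $F$, so $t$ is a
uniformizer in it. It therefore contains no ramified finite
extension of $K$. Its intersection with $K^s$ is thus the maximal
unramified extension of $K$, which proves surjectivity.
An element of the kernel fixes $t^{1/n}$ for every $n$ prime to $p$.
Since $t$ is a uniformizer for $w$, such an element lies in the wild
inertia group of $\bar w$, which is pro-$p$.

For the last assertion, lift
$(\rho,\mathrm{id}):G_K\to G_\kappa\times_{G_k}G_K$ to $D$ by
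Lemma~\ref{lem:lifting}.
\end{proof}

\subsection{A section normalizing a Sylow subgroup}

\begin{proposition}\label{prop:normalizing}
There are a section $s_0:G_K\to D$ and a Sylow $p$-subgroup $Q$ of
$D^0$ such that $s_0(G_K)$ normalizes $Q$ and
$s_0(I_K)\subseteq I_w$.
\end{proposition}

\begin{proof}
Because $k$ is algebraically closed in $\kappa$, the sequence
\[
 1\longrightarrow G_{\kappa\bar k}\longrightarrow G_\kappa
 \longrightarrow G_k\longrightarrow1
\]
is exact. Let $S$ be a Sylow $p$-subgroup of $G_{\kappa\bar k}$.
By the Frattini argument, some lift of Frobenius normalizes $S$.
This lift defines a section $G_k\to N_{G_\kappa}(S)$.
Let $\rho_0$ be its composite with $G_K\to G_k$, and let $s_0$ be a
section inducing $\rho_0$, as in Lemma~\ref{lem:fiber-product}.
Since $\rho_0(I_K)=1$, we have $s_0(I_K)\subseteq I_w$.

By the same lemma, $D^0\to G_{\kappa\bar k}$ is surjective with
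pro-$p$ kernel. The inverse image $Q$ of $S$ is therefore a Sylow
$p$-subgroup of $D^0$. It is normalized by $s_0(G_K)$ because $S$ is
normalized by $\rho_0(G_K)$.
\end{proof}

\section{Ramification and the index}
\label{sec:index}

We introduce a quotient of $\pi_1(X)$ in which points have bounded
ramification. We then show that the decomposition group of an
essential valuation has an infinite Sylow $p$-subgroup in a suitable
quotient of this kind.

\subsection{The quotient attached to a stable model}
\label{subsec:quotient}

Let $Y\to X$ be a connected finite \'etale Galois cover of degree
$m$. Let $L$ be its constant field, and suppose that $Y$ has a stable
model $\cY$ over $\cO_L$. Every connected finite \'etale cover of $X$
is dominated by such a cover, by the stable reduction theorem
\cite{DM}.

Since $\cY$ is normal, $\pi_1(Y)\to\pi_1(\cY)$ is surjective.
The group $\Gal(Y/X)$ acts on $\cY$ by uniqueness of the stable
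model, so the kernel is normal in $\pi_1(X)$. Put
\[
 \Lambda_Y=\pi_1(X)\big/\ker\bigl(\pi_1(Y)\to\pi_1(\cY)\bigr).
\]
This countably based group contains $\pi_1(\cY)$ as a normal subgroup
of index $m$.

\begin{lemma}\label{lem:bounded}
Let $M/\Kh$ be finite and let $x\in X(M)$.
The image of $s_x(I_M)$ in $\Lambda_Y$ has order dividing $m$.
\end{lemma}

\begin{proof}
Let $M'/M$ be the Galois extension with
$G_{M'}=s_x^{-1}(\pi_1(Y))$. The point $x$ lifts to a morphism
$\Spec M'\to Y$, which extends to $\Spec\cO_{M'}\to\cY$ by
properness. Hence $G_{M'}\to\pi_1(\cY)$ factors through
$\pi_1(\Spec\cO_{M'})=G_{M'}/I_{M'}$.
The image of $I_M$ in $\Lambda_Y$ is thus a quotient of $I_M/I_{M'}$,
and the latter group embeds in $\Gal(Y/X)$.
\end{proof}

\begin{proposition}[An index criterion]\label{prop:index}
Let $s$ be a section of \eqref{eq:extension}. If the image of
$s(I_K)$ in $\Lambda_Y$ has order divisible by $p^\infty$, then $s$
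has unbounded index.
\end{proposition}

\begin{proof}
Fix $r\geq1$, and let $p^a$ be the exact power of $p$ dividing $m$.
Choose an open normal subgroup $W\subset\pi_1(X)$ containing the
kernel of $\pi_1(X)\to\Lambda_Y$ such that
\[
 p^{r+a}\mid\#\bigl(s(I_K)W/W\bigr).
\]
Put $U=(W\cap\Delta)\,s(G_K)$. This is an open subgroup with
$U\cap\Delta=W\cap\Delta$, and $X_U$ is a neighborhood of $s$.

Take a closed point of $(X_U)_{\Kh}$ with residue field $M$, and let
$x\in X(M)$ be its image. We may choose $s_x$ to take values in $U$.
For $\gamma\in G_M$, we then have
\[
 s_x(\gamma)s(\gamma)^{-1}\in U\cap\Delta\subseteq W.
\]
Thus $s(I_M)W/W=s_x(I_M)W/W$, and this group has order dividing $m$
by Lemma~\ref{lem:bounded}. Its index in $s(I_K)W/W$ divides
$[I_K:I_M]$, which in turn divides $[G_K:G_M]=[M:\Kh]$.
It follows that $p^r\mid[M:\Kh]$. Hence $p^r\mid\ind(X_U)$.
\end{proof}

\subsection{The image of an essential decomposition group}

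We use the following consequence of \cite[Thm.~4.3.1]{Raynaud}.

\begin{theorem*}[Raynaud]
A smooth proper connected curve of genus at least two over an
algebraically closed field of characteristic $p$ has a connected
finite \'etale cover of positive $p$-rank.
\end{theorem*}

The fundamental group of a proper curve of positive $p$-rank maps onto
$\Z_p$. A curve as in the theorem therefore has connected \'etale
covers of degree divisible by any prescribed power of $p$.

\begin{proposition}\label{prop:visible}
Let $w$ be smooth and essential, and retain the notation of
Section~\ref{sec:decomposition}. There is a cover $Y$ as in
Subsection~\ref{subsec:quotient} such that the image of $I_w$ in
$\Lambda_Y$ is finite, while the image of $D^0$ has order divisible
by $p^\infty$.
\end{proposition}

\begin{proof}
Choose $Y$ to dominate a cover showing that $w$ is essential, and let
$w_Y$ be the restriction of $\bar w$ to $K(Y)$.
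The extensions of $w$ to $K(Y)$ are conjugate, and the genus of a
function field over a perfect field does not decrease in a finite
extension. Thus the residue field of $w_Y$ has genus at least two.

The center of $w_Y$ on $\cY$ is the generic point of a component of
the special fiber. Indeed, the minimal desingularization of $\cY$
adds only curves of genus zero. Any divisorial valuation centered at
a closed point of that regular model is reached by finitely many
blowups of closed points \cite[Thm.~8.3.26]{Liu}, and so also has
residue field of genus zero. Let $C/\bar k$ be the normalization of
the geometric component selected by $\bar w$. Its genus is at least
two.

A finite \'etale cover of $\cY$ is unramified at $w_Y$.
Hence $I_w\cap G_{K(Y)}$ has trivial image in $\Lambda_Y$, which
proves the first assertion.

For the second, fix $r$ and choose a connected finite \'etale cover
$C'\to C$ of degree $d$ divisible by $p^r$, using Raynaud's theorem.
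Take trivial covers of degree $d$ on the other normalized components
of $\cY_{\bar k}$, and identify the two fibers at each node
arbitrarily. This gives a finite \'etale cover of $\cY_{\bar k}$ whose
pullback to $C$ is $C'$. It is defined over a finite field.
By \cite[Exp.~X, Thm.~2.1]{SGA1}, it lifts to a finite \'etale cover
\[
 \cY'\longrightarrow\cY\otimes_{\cO_L}\cO_{L'}
\]
for some finite unramified extension $L'/L$.

The group $D^0\cap G_{K(Y)}$ is the decomposition group of $\bar w$
over the compositum $K^sK(Y)$. Since $\cY$ is smooth over $\cO_L$ at
the center of $w_Y$, the residue field of this compositum is
$\bar k(C)$. The group therefore acts on the $d$ sheets of $\cY'$
through its surjection onto $G_{\bar k(C)}$. This action is transitive
because $C'$ is connected. It also factors through the image of the
group in
\[
 \pi_1(\cY\otimes_{\cO_L}\cO_{L'})
 \subseteq\pi_1(\cY)\subseteq\Lambda_Y.
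\]
Thus $d$ divides the order of the image of $D^0$ in $\Lambda_Y$.
Since $r$ was arbitrary, the assertion follows.
\end{proof}

\section{Proof of the main theorem and applications}
\label{sec:proofs}

\subsection{Sections of unbounded index}

\begin{theorem}\label{thm:essential}
If $K(X)$ has a smooth essential valuation, then $\Sec(X)$ contains
$2^{\aleph_0}$ birationally liftable classes of unbounded index.
\end{theorem}

\begin{proof}
Choose $s_0$ and $Q$ by Proposition~\ref{prop:normalizing}, and choose
$Y$ by Proposition~\ref{prop:visible}.
Let $\phi_0:G_K\to\Lambda_Y$ be induced by $s_0$, and let $P$ be the
image of $Q$ in $\Lambda_Y$. Since $s_0(I_K)\subseteq I_w$, the group
$\phi_0(I_K)$ is finite. The group $P$ is a Sylow $p$-subgroup of the
image of $D^0$, so it is infinite. It is normalized by $\phi_0(G_K)$.

Proposition~\ref{prop:twists} gives $2^{\aleph_0}$ cocycles
$c\in Z^1(G_K,P)$ such that the homomorphisms $c\phi_0$ are pairwise
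nonconjugate and satisfy $(c\phi_0)(I_K)\supseteq P$.
Lift each $c$ to $\widetilde c\in Z^1(G_K,Q)$ by
Lemma~\ref{lem:lifting}. As $Q\subseteq D^0$, the homomorphism
\[
 \widetilde c\,s_0:G_K\longrightarrow D\subset G_F
\]
is a section of $G_F\to G_K$. The induced section of
\eqref{eq:extension} is birationally liftable and maps to $c\phi_0$
in $\Lambda_Y$. It has unbounded index by
Proposition~\ref{prop:index}. These sections are pairwise
nonconjugate because their images in $\Lambda_Y$ are.
\end{proof}

\begin{corollary}\label{cor:stable}
Parts \textup{(i)} and \textup{(ii)} of the main theorem hold.
\end{corollary}

\begin{proof}
Part~(i) follows from Lemma~\ref{lem:essential} and
Theorem~\ref{thm:essential}. For~(ii), choose a finite separable
extension $K_0/K$ over which $X$ has stable reduction and all
components of the special fiber are geometrically irreducible.
Both properties persist under every further finite extension.
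\end{proof}

\subsection{Ramification in the case of good reduction}

In this subsection, $X$ has a smooth proper model $\cX$ over $\cO_K$.
We may take $Y=X$ in Subsection~\ref{subsec:quotient}, so that
\[
 \Lambda_X=\pi_1(\cX)=\pi_1(X_k),
\]
and the quotient map is $\spe$. Put $\Delta_k=\pi_1(X_{\bar k})$.
The next lemma is Stix's weight argument
\cite[Prop.~91]{StixBook}, in the form that we need.

\begin{lemma}\label{lem:no-tame}
For every homomorphism $\rho:G_K\to\pi_1(X_k)$ over $G_k$, the group
$\rho(I_K)$ is pro-$p$.
\end{lemma}

\begin{proof}
Let $\ell\ne p$, and let $T$ be a Sylow $\ell$-subgroup of $I_K$.
The tame character identifies $T$ with $\Z_\ell(1)$.
Let $\tau$ generate $T$. By the Frattini argument, some lift
$\sigma\in G_K$ of arithmetic Frobenius normalizes $T$, and then
$\sigma\tau\sigma^{-1}=\tau^q$.

Suppose that $\rho(\tau)\ne1$. Choose an open subgroup
$W\subset\Delta_k$ which is normal in $\pi_1(X_k)$ and does not
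contain $\rho(\tau)$. The open subgroup $U=W\rho(T)$ of $\Delta_k$ is
normalized by $\rho(\sigma)$. Together with $\rho(\sigma)$, it
generates the fundamental group of a geometrically connected \'etale
cover of $X_k$. The maximal abelian pro-$\ell$ quotient of $U$ is the
$\ell$-adic Tate module of the Jacobian of this cover.
The image of $\rho(\tau)$ in that module is nonzero, because
$\rho(\tau)$ generates the nontrivial cyclic $\ell$-group $U/W$.
It is an eigenvector of Frobenius with eigenvalue $q$.
This contradicts Weil's theorem that all eigenvalues have absolute
value $q^{1/2}$. Hence $\rho(T)=1$ for every $\ell\ne p$.
\end{proof}

\begin{theorem}\label{thm:good}
\leavevmode
\begin{enumerate}[label=\textup{(\roman*)}]
\item
Every homomorphism $\rho:G_K\to\pi_1(X_k)$ over $G_k$ equals
$\spe\circ s$ for some birationally liftable section $s$.
\item
A closed subgroup $P\subseteq\Delta_k$ equals $\Ram(s)$ for some
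section $s$ if and only if $P$ is pro-$p$ and its normalizer in
$\pi_1(X_k)$ maps onto $G_k$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $w$ be the valuation attached to $X_k$, so that $\kappa=k(X_k)$.
The composite $D\to\pi_1(X)\to\pi_1(X_k)$ is also the composite of
the natural surjections $D\to G_\kappa\to\pi_1(X_k)$.
By Lemma~\ref{lem:fiber-product}, it suffices for~(i) to lift $\rho$
to $G_\kappa$.

Put $H=\rho(G_K)$. The group $H_0=H\cap\Delta_k=\rho(I_K)$ is pro-$p$
by Lemma~\ref{lem:no-tame}. Let $\widetilde H$ and $\widetilde H_0$
be their inverse images in $G_\kappa$, and choose a Sylow
$p$-subgroup $S$ of $\widetilde H_0$. It maps onto $H_0$.
By the Frattini argument, some $\varphi\in\widetilde H$ lifts
Frobenius and normalizes $S$. The closed subgroup generated by
$\varphi$ maps isomorphically onto $G_k$. Therefore
\[
 S\rtimes\overline{\langle\varphi\rangle}\longrightarrow H
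\]
is surjective, with kernel contained in $S$.
Lemma~\ref{lem:lifting} supplies the required lift.

The conditions in~(ii) are necessary by Lemma~\ref{lem:no-tame} and
the normality of $I_K$ in $G_K$. Conversely, suppose that they hold.
A lift of Frobenius normalizing $P$ defines a homomorphism
$\phi_0:G_K\to\pi_1(X_k)$ over $G_k$ which is trivial on $I_K$.
Proposition~\ref{prop:twists} gives a $P$-twist $\rho$ with
$\rho(I_K)=P$. Now apply~(i).
\end{proof}

Let $\pi_1^{(p')}(X)$ be the quotient of $\pi_1(X)$ obtained by
replacing $\Delta$ with its maximal quotient of order prime to $p$.
Define $\pi_1^{(p')}(X_k)$ in the same way.

\begin{corollary}\label{cor:prime-to-p}
Suppose that $X$ has good reduction, and let $x\in X(\Kh)$.
There are $2^{\aleph_0}$ birationally liftable classes of unbounded
index which induce the same section class of $\pi_1^{(p')}(X)$ as
$s_x$.
\end{corollary}

\begin{proof}
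Let $R=\ker(\pi_1(X_k)\to\pi_1^{(p')}(X_k))$, and let $P$ be a Sylow
$p$-subgroup of $\Delta_k$. Then $P\subseteq R$, and $P$ is infinite
by Raynaud's theorem. The homomorphism $\spe\circ s_x$ factors through
$G_k$. By the Frattini argument applied to $R$, its value at Frobenius
is congruent modulo $R$ to an element normalizing $P$.
Use that element to define $\phi_0$ as in the preceding proof.

Every $P$-twist of $\phi_0$ agrees with $\spe\circ s_x$ modulo $R$.
Proposition~\ref{prop:twists}, Theorem~\ref{thm:good}(i), and
Proposition~\ref{prop:index} give $2^{\aleph_0}$ birationally liftable
classes of unbounded index that specialize to such twists.
Finally, Grothendieck's specialization theorem
\cite[Exp.~X, Cor.~3.9]{SGA1} gives
\[
 \pi_1^{(p')}(X)\cong\pi_1^{(p')}(X_k)\times_{G_k}G_K.
\]
All these sections therefore agree with $s_x$ in $\pi_1^{(p')}(X)$.
\end{proof}

\subsection{The weak and birational conjectures}

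The weak section conjecture asserts that a curve with a section has a
rational point.

\begin{corollary}\label{cor:weak}
For every local field $K$ of characteristic $p$ and every $r\geq1$,
there is a non-isotrivial smooth proper geometrically connected curve
$Y/K$ of genus at least two such that $G_{K(Y)}\to G_K$ splits and
$p^r\mid\ind(Y)$.
\end{corollary}

\begin{proof}
Choose an elliptic curve over $k$ with two distinct rational points,
and identify those points. The result is a geometrically irreducible
stable curve of genus two with one node. By the deformation theory of
stable curves \cite{DM}, it is the special fiber of a stable curve
over $\cO_K\cong k[[t]]$ with smooth generic fiber $X$.
By Corollary~\ref{cor:stable}, $X$ has a birationally liftable section
of unbounded index. Let $Y$ be a neighborhood with $p^r\mid\ind(Y)$.
Then $G_{K(Y)}\to G_K$ splits.

The Jacobian of $X$ has positive toric rank and is a quotient of the
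Jacobian of $Y$. Hence $Y$ does not have potentially good reduction.
In particular, it is not isotrivial.
\end{proof}

\begin{corollary}\label{cor:birational}
Let $X/K$ be a smooth proper geometrically connected curve of any
genus with $X(K)\ne\varnothing$. There are a section $s$ of
$G_{K(X)}\to G_K$ and a finite separable extension $F''/K(X)$ such
that $s(G_K)\subseteq G_{F''}$ and the normal proper model of $F''$
over $K$ has no $\Kh$-point. Thus $s$ does not lie over any rational
or purely inseparable point of $X$.
\end{corollary}

\begin{proof}
On a regular proper model, a rational point specializes to a smooth
rational point of the special fiber. The component containing it has
multiplicity one and is geometrically irreducible, so it defines a
smooth valuation $w$ of $F=K(X)$. Choose a finite separable extension
$\kappa'/\kappa$ of genus at least two with exact constant field $k$.
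For example, take an Artin--Schreier extension defined by a function
having a pole of sufficiently large order prime to $p$.
Lifting its defining polynomial gives a separable extension $F'/F$
of the same degree in which $w$ is unramified, with residue field
$\kappa'$. The field $K$ is algebraically closed in $F'$, since $t$
remains a uniformizer and $k$ is algebraically closed in $\kappa'$.

After a finite purely inseparable extension $K'/K$, the field $F'K'$
has a smooth proper model $Y$ over $K'$. This extension changes
neither the absolute Galois groups nor $\Kh$.
As $K'/K$ is defined by an Eisenstein polynomial, the extended
valuation is smooth over $K'$ and still has residue field $\kappa'$.
Thus $Y$ has genus at least two and the valuation is essential.

Theorem~\ref{thm:essential} gives a birational section of $Y$ with a
neighborhood having no $\Kh$-point. By invariance under purely
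inseparable extensions, the function field of this neighborhood is
$F''K'$ for a finite separable extension $F''/F'$. Its smooth model is
universally homeomorphic to the normal proper model of $F''$, so the
two have the same points over the perfect field $\Kh$.
This proves the first assertion. If $s$ lay over a rational or purely
inseparable point of $X$, the inclusion $s(G_K)\subseteq G_{F''}$
would give a point of the same kind on the model of $F''$.
\end{proof}

\begin{remark}[An example of genus two]
Let $K=\mathbb F_3((t))$, and let $h\in\cO_K[x]$ be any polynomial of
degree at most six. The proper curve
\[
 X:\quad y^2=-(x^3-x)^2-1+t\,h(x)
\]
has good reduction. The reduced sextic takes the nonsquare value $-1$
at every element of $\mathbb F_3$, and its leading coefficient is
$-1$. Thus the special fiber has no rational point, and
$X(\Kh)=\varnothing$. Nevertheless, Corollary~\ref{cor:stable} gives
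$2^{\aleph_0}$ birationally liftable section classes.
\end{remark}

\end{document}
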